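# The $p$-adic representations of finite height

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $p$-adic representations of $\mathrm{Gal}(\overline{\mathbf Q}_p/K)$ that have finite height in Fontaine's sense, for an arbitrary finite extension $K$ of $\mathbf Q_p$. They are the ones that agree, over the cyclotomic extension of $K$, with a crystalline representation of the Galois group of an abelian extension of $\mathbf Q_p$. For $K=\mathbf Q_p$, they are also the only ones whose Frobenius matrix can be continued across the circle of radius $p^{-1/(p-1)}$. The proof uses $(\varphi,\Gamma)$-modules over the Robba ring, vector bundles on a Tate curve, and a descent argument for monodromy groups.

**Contents**

Introduction
1. $(\varphi,\Gamma)$-modules
2. Analytic continuation of Frobenius
3. Representations with constant Frobenius
4. The classification

## Introduction

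Fix a prime $p$, a finite extension $K$ of $\mathbf Q_p$ and a $p$-adic representation $V$ of $G_K=\mathrm{Gal}(\overline{\mathbf Q}_p/K)$. When he introduced $(\varphi,\Gamma)$-modules, Fontaine [Fo] singled out the representations *of finite height*. For $K$ unramified, these are the ones whose $(\varphi,\Gamma)$-module can be written with power series in place of Laurent series. The theory of Wach modules [Be2] rests on this property. Fontaine conjectured, and Colmez [Co] proved, that crystalline representations have finite height when $K$ is unramified. This leaves two questions. Which representations have finite height without being de Rham? What becomes of Fontaine's conjecture for a general ramified $K$? We answer both by determining all representations of finite height, for every $K$.

We start with the definition. Let $K_n=K(\zeta_{p^n})$, $K_\infty=\bigcup_nK_n$ and $H_K=\mathrm{Gal}(\overline{\mathbf Q}_p/K_\infty)$. The $(\varphi,\Gamma)$-module of $V$ is $\mathbf D(V)=(\mathbf B\otimes V)^{H_K}$, where $\mathbf B$ is Fontaine's field. This field has a subring $\mathbf B^+$ of periods without denominators (see §1.1), and $V$ has finite height if
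$$\mathbf D^+(V)=(\mathbf B^+\otimes_{\mathbf Q_p}V)^{H_K}$$
contains a basis of $\mathbf D(V)$.

This condition involves only $H_K$, so it is unaffected by the following kind of twist. Let $\chi$ be the cyclotomic character and let $\Theta\in\mathrm{End}_{G_K}(V)$. For $n$ large, we write $V(-\Theta)$ for the representation of $G_{K_n}$ on the space $V$ given by
$$g\longmapsto \exp(-\Theta\log\chi(g))\circ g .$$
Finally, put $K^a=K\cap\mathbf Q_p^{\mathrm{ab}}$.

**Theorem A.** *The following conditions on a $p$-adic representation $V$ of $G_K$ are equivalent:*

1. *$V$ has finite height;*
2. *$V$ extends to a representation $V'$ of $G_{K^a}$ having an endomorphism $\Theta$ such that $V'(-\Theta)$ is a crystalline representation of $G_{K^a_n}$ for $n$ large;*
3. *there are a finite abelian extension $L$ of $\mathbf Q_p$ contained in $K_\infty$ and a crystalline representation $W$ of $G_L$ such that $V\simeq W$ as representations of $H_K$.*

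Now take $K=\mathbf Q_p$. By the theorem of Cherbonnier and Colmez, every $V$ has a $(\varphi,\Gamma)$-module $\mathbf D_{\mathrm{rig}}(V)$ over the Robba ring $\mathcal R$, so its Frobenius is given by a matrix converging on some annulus $\rho<|X|<1$. In the case of finite height, the matrix can be taken to converge on the whole disc. We deduce Theorem A from the following stronger criterion.

**Theorem B.** *A $p$-adic representation $V$ of $G_{\mathbf Q_p}$ has finite height if and only if there are a radius $\rho<p^{-1/(p-1)}$ and a basis of $\mathrm{Frac}(\mathcal R)\otimes\mathbf D_{\mathrm{rig}}(V)$ in which the matrix of $\varphi$ is meromorphic on $\rho<|X|<1$. This becomes false if $\rho=p^{-1/(p-1)}$ is allowed.*

We also compute $\mathbf D^+(V)$ and the determinant of $\varphi$ on it (Theorem 3.3.1). The classification has the following consequences.

**Corollary C.**

1. *Let $V$ have finite height. If $V$ is Hodge–Tate, or is irreducible with at least one integral Sen weight, then $V$ becomes crystalline over some $K_n$.*
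2. *A crystalline representation $V$ of $G_K$ has finite height if and only if the Hodge filtration of $K\otimes_{K_0}\mathbf D_{\mathrm{cris}}(V)$ is defined over $K^a$. Here $K_0$ is the maximal unramified subfield of $K$.*
3. *The rational Tate module of a Lubin–Tate group of $K$ has finite height if and only if $K/\mathbf Q_p$ is abelian. Thus Fontaine's conjecture holds for $K$ exactly when $K/\mathbf Q_p$ is abelian.*
4. *Let $E/\mathbf Q_p$ be finite. An absolutely irreducible $E$-linear representation of $G_{\mathbf Q_p}$ has finite height if and only if, after enlarging $E$, some twist of it by a character of $\mathrm{Gal}(\mathbf Q_p(\mu_{p^\infty})/\mathbf Q_p)$ becomes crystalline over some $\mathbf Q_p(\zeta_{p^n})$.*

Theorem B is proved in §4.1, and Theorem A and Corollary C in §4.3. Chapter 1 collects the results that we quote. Chapter 2 contains the main step: a Frobenius matrix that crosses the critical circle can be made constant. In Chapter 3 we construct $\Theta$ and $\mathbf D^+(V)$ from a constant basis. Chapter 4 passes from $\mathbf Q_p$ to a general $K$.

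Some cases were known. Over an unramified base, Wach [Wa] proved that a de Rham representation of finite height is potentially crystalline. Berger and Breuil [BB] and Kisin and Ren [KR] extended Colmez's theorem to representations that become crystalline in the cyclotomic tower, so the implication (3)⇒(1) of Theorem A is essentially theirs. For the Kummer tower, the analogous problem for finite $E(u)$-height was solved by Gao [Ga]; no twist occurs there.

## 1. $(\varphi,\Gamma)$-modules

This chapter fixes notation and recalls known results. We choose compatible primitive roots of unity $\zeta_{p^n}$ and put $F_n=\mathbf Q_p(\zeta_{p^n})$ for $n\geq0$. We write
$$G=G_{\mathbf Q_p},\qquad H=H_{\mathbf Q_p},\qquad \Gamma=G/H,\qquad \Gamma_n=\mathrm{Gal}(F_\infty/F_n).$$

### 1.1. Rings of periods and rings of functions

Let $\widetilde{\mathbf E}$ be the tilt of $\mathbf C_p$, with ring of integers $\widetilde{\mathbf E}^+$, and let $X=[(\zeta_{p^n})_n]-1\in W(\widetilde{\mathbf E}^+)$. Let $\mathcal O_{\mathcal E}$ be the $p$-adic completion of $\mathbf Z_p[[X]][1/X]$ and let $\mathcal E=\mathcal O_{\mathcal E}[1/p]$.

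The field $\mathbf B$ is the completion of the maximal unramified extension of $\mathcal E$ in $W(\widetilde{\mathbf E})[1/p]$. The ring $\mathbf B^+=\mathbf B\cap W(\widetilde{\mathbf E}^+)[1/p]$ lies in the subfield $\mathbf B^\dagger$ of overconvergent elements. None of these depends on $K$. The $H$-invariants of $\mathbf B$, $\mathbf B^+$ and $\mathbf B^\dagger$ are respectively $\mathcal E$, the ring $\mathcal E^+=\mathbf Z_p[[X]][1/p]$, and a field $\mathcal E^\dagger$.

Let $C_\rho$ be the annulus $\rho<|X|<1$ over $\mathbf Q_p$. Put $\mathcal R=\bigcup_{\rho<1}\mathcal O(C_\rho)$ and $\mathcal K=\mathrm{Frac}(\mathcal R)$. Let $\mathcal R^+$ be the ring of analytic functions on the open unit disc and let $\mathcal M=\mathrm{Frac}(\mathcal R^+)$. By Lazard's results [La], $\mathcal M$ is the field of all meromorphic functions on the disc, and every vector bundle on the disc is free. The field $\mathcal E^\dagger$ consists of the bounded elements of $\mathcal R$, and $\mathcal R^+\cap\mathcal E^\dagger=\mathcal E^+$.

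**Proposition 1.1.1.** *We have $\mathrm{GL}_d(\mathcal R)=\mathrm{GL}_d(\mathcal R^+)\cdot\mathrm{GL}_d(\mathcal E^\dagger)$.*

*Proof.* See [Ke1, Prop. 6.5] and the proof of [Ki, Lemma 1.3.13]. ∎

The actions are $\varphi(X)=(1+X)^p-1$ and $\gamma(X)=(1+X)^{\chi(\gamma)}-1$. We use the same letters for the corresponding self-maps of the disc. The function $t=\log(1+X)$ satisfies $\varphi(t)=pt$ and $\gamma(t)=\chi(\gamma)t$. Its zeros are simple, and they are the closed points $\zeta_{p^m}-1$ for $m\geq0$. We put
$$\rho_0=|\zeta_p-1|=p^{-1/(p-1)}.$$

**Lemma 1.1.2.** *Let $\gamma\in\Gamma$ have infinite order. A $\gamma$-stable set of points of the disc that meets each circle $|X|=r$ in a finite set consists of zeros of $t$.*

*Proof.* The map $\gamma$ preserves $|X|$, so each geometric point $x$ of the set is fixed by some $\gamma^i$ with $i\geq1$. Then $\chi(\gamma)^it(x)=t(x)$, so $t(x)=0$. ∎

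### 1.2. The functor $\mathbf D^+$

We have $\mathbf B\otimes_{\mathbf B^{H_K}}\mathbf D(V)=\mathbf B\otimes V$. Hence a representation $V$ of $G_K$ has finite height if and only if $\mathbf D^+(V)$ spans $\mathbf B\otimes V$ over $\mathbf B$. This property depends only on $V|_{H_K}$. It passes to quotients and to restrictions to open subgroups.

**Proposition 1.2.1.** *Let $V$ be a representation of $G$ and $T$ a stable lattice in $V$, with associated $\mathcal O_{\mathcal E}$-lattice $\mathbf D(T)\subset\mathbf D(V)$.*

1. *The $\mathcal E^+$-module $\mathbf D^+(V)$ is free of finite rank, and $\mathcal E\otimes_{\mathcal E^+}\mathbf D^+(V)\to\mathbf D(V)$ is injective.*
2. *Every finitely generated $\varphi$-stable $\mathbf Z_p[[X]]$-submodule of $\mathbf D(T)$ lies in $\mathbf D^+(V)$.*

*Proof.* See [Fo, B.1.4 and B.1.8]. ∎

**Lemma 1.2.2.** *Every representation $V$ of $G$ has a subrepresentation $U$ of finite height with $\mathbf D^+(U)=\mathbf D^+(V)$.*

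*Proof.* The $\mathcal E$-span of $\mathbf D^+(V)$ is a sub-$(\varphi,\Gamma)$-module of an étale module, hence is étale. By Fontaine's equivalence it equals $\mathbf D(U)$ for a subrepresentation $U$. Then $\mathbf D^+(V)$ lies in $(\mathbf B^+\otimes V)\cap(\mathbf B\otimes U)=\mathbf B^+\otimes U$. ∎

### 1.3. Crystalline representations and Sen's operator

For a representation $V$ of $G_{F_n}$, put $\mathbf D^\dagger(V)=(\mathbf B^\dagger\otimes V)^H$ and $\mathbf D_{\mathrm{rig}}(V)=\mathcal R\otimes_{\mathcal E^\dagger}\mathbf D^\dagger(V)$. As $\varphi$-modules, these depend only on $V|_H$.

**Theorem 1.3.1.** *Let $V$ be a representation of $G_{F_n}$.*

1. *We have $\mathcal E\otimes_{\mathcal E^\dagger}\mathbf D^\dagger(V)=\mathbf D(V)$, and $\mathbf D_{\mathrm{rig}}$ is a fully faithful functor to $(\varphi,\Gamma_n)$-modules over $\mathcal R$.*
2. *We have $\mathbf D_{\mathrm{cris}}(V)=\mathbf D_{\mathrm{rig}}(V)[1/t]^{\Gamma_n}$. If $V$ is crystalline, then $\mathbf D_{\mathrm{rig}}(V)[1/t]=\mathcal R[1/t]\otimes\mathbf D_{\mathrm{cris}}(V)$.*
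3. *If $V$ is semistable, then $\mathbf D_{\mathrm{rig}}(V)[1/t]=(\mathcal R[1/t][\log X]\otimes\mathbf D_{\mathrm{st}}(V))^{N=0}$. Here $N$ acts on the first factor as a nonzero constant times $d/d(\log X)$.*

*Proof.* For (1), see [CC] and [Ke2, Thm. 6.3.3]. For (2) and (3), see [Be1, Thm. 3.6 and Prop. 3.7]. ∎

For a representation $V$ of $G_K$, let $\mathrm{Sen}(V)\in\mathrm{End}_{\mathbf C_p}(\mathbf C_p\otimes V)$ be Sen's operator [Se], normalised to be $1$ on $\mathbf Q_p(1)$. It is functorial and unchanged by restriction to open subgroups. Its eigenvalues are the Sen weights, and $V$ is Hodge–Tate exactly when it is diagonalisable with integral eigenvalues. It is obtained by differentiating the action of $\mathrm{Gal}(K_\infty/K)$, so
$$\mathrm{Sen}(V(-\Theta))=\mathrm{Sen}(V)-\Theta .$$

## 2. Analytic continuation of Frobenius

Throughout this chapter, $\Delta$ is a $\mathcal K$-vector space of dimension $d$ with commuting semilinear actions of $\varphi$ and of the abstract group $\Gamma$. We are given a basis $\mathbf e$, written as a row, with $\varphi(\mathbf e)=\mathbf eP$. We assume that
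$$P\in\mathrm{GL}_d(\mathcal K)\ \text{ is meromorphic on } C_\rho\ \text{ for some }\rho<\rho_0 .$$
After increasing $\rho$, we may assume $\rho>\rho_0/p$.

Our aim is to find a basis in which all the matrices are constant. For systems with rational coefficients, rigidity results of this kind are due to Schäfke and Singer [SS].

### 2.1. Continuation of the action of $\Gamma$

The next lemma is a form of regularisation by Frobenius; compare [Be1, §3] and [Be5].

**Lemma 2.1.1.** *Let $Q$ be an $s\times s$ matrix of meromorphic functions on $C_\rho$. Every solution $y\in\mathcal K^s$ of $\varphi(y)=Qy$ lies in $\mathcal M^s$.*

*Proof.* Meromorphic continuation is unique, so we may extend scalars to $F_1$. Then $\varphi$ is a Galois covering of the disc by itself, with group $\mu_p$ acting by $1+X\mapsto\zeta(1+X)$.

Suppose that $y$ is meromorphic on $C_r$, with $r\geq\rho$. Then $z=Qy$ is meromorphic on $C_r$. Near the boundary of the disc it equals $y\circ\varphi$, so it is $\mu_p$-invariant there.

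If $r\geq\rho_0$, then $C_r=\varphi^{-1}(C_{r^p})$. The function $z$ is invariant on all of $C_r$, so it descends to $C_{r^p}$, where it continues $y$. We replace $r$ by $\max(r^p,\rho)$, and after finitely many steps we have $r<\rho_0$.

If $r<\rho_0$, the $p$ translates of the disc $|X|\leq r$ under $\mu_p$ are disjoint. The translates of $C_r$ therefore cover the unit disc. Any two of them have a connected intersection, which contains a neighbourhood of the boundary. So the translates of $z$ glue to a $\mu_p$-invariant meromorphic function on the whole disc. It descends along $\varphi$ to the required continuation of $y$. ∎

**Corollary 2.1.2.** *The $\mathcal M$-span $\mathbf M$ of $\mathbf e$ is stable under $\Gamma$.*

*Proof.* Write $\gamma(\mathbf e)=\mathbf eG_\gamma$. Since $\varphi$ and $\gamma$ commute, $\varphi(G_\gamma)=P^{-1}G_\gamma\,\gamma(P)$. This is a linear system in the entries of $G_\gamma$, with coefficients meromorphic on $C_\rho$. ∎

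### 2.2. An equivariant vector bundle

Let $B$ be the disc $|X|<\rho_0$. The function $t$ is a coordinate on $B$, with $|t|=|X|$. In this coordinate, $\varphi$ and $\gamma$ are multiplication by $p$ and by $\chi(\gamma)$.

Choose $\gamma_1,\gamma_2\in\Gamma$ generating a subgroup $\Gamma'\simeq\mathbf Z^2$. For instance, take $\chi(\gamma_1)$ and $\chi(\gamma_2)$ to be distinct primes other than $p$. By Lemma 1.1.2, $\Gamma'$ acts freely on the nonzero closed points of $B$.

For a closed point $x$ of $B$, let $\mathcal O_x\subset\mathcal M$ be the ring of functions regular at $x$. A *lattice at $x$* is a free $\mathcal O_x$-submodule of $\mathbf M$ of rank $d$. Let $L_x$ be the one spanned by $\mathbf e$. An element $\gamma\in\Gamma$ carries lattices at $\gamma x$ to lattices at $x$.

**Lemma 2.2.1.** *There is a lattice $L'_0$ at $0$ with $\gamma_1(L'_0)=L'_0$.*

*Proof.* It suffices to find such a lattice in $\mathbf Q_p((t))\otimes\mathbf M$. We use the slope decomposition of difference modules over a complete field with an isometric automorphism [Ke3, §14.4], applied to $\gamma_1$ and the $t$-adic valuation $v$. It says the following. The module is uniquely a direct sum of pure modules of distinct slopes. The slope of a pure module is $v(\det)/\mathrm{rank}$. A pure module of slope $0$ has a basis with matrix in $\mathrm{GL}(\mathbf Q_p[[t]])$.

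By uniqueness, $\gamma_2$ preserves each pure summand. Let $w$ span the top exterior power of a summand, and write $\gamma_1w=aw$ and $\gamma_2w=bw$. Then $\gamma_2(a)b=\gamma_1(b)a$. Comparing leading coefficients gives $\chi(\gamma_2)^{v(a)}=\chi(\gamma_1)^{v(b)}$, so $v(a)=0$. Thus every slope is $0$. ∎

The next argument is related to the periodicity method of de Shalit [dS].

**Lemma 2.2.2.** *There are lattices $L'_x$, for $x\neq0$ in $B$, with $\gamma(L'_{\gamma x})=L'_x$ for all $\gamma\in\Gamma'$. In each closed subdisc of $B$ we have $L'_x=L_x$ for all but finitely many $x$.*

*Proof.* Call $y$ *bad* if $\gamma_i(L_{\gamma_iy})\neq L_y$ for $i=1$ or $2$. A bad point is a pole of some $G_{\gamma_i}^{\pm1}$, so each closed subdisc contains only finitely many.

The orbit $\Gamma'x$ lies on one circle. Hence the function $\gamma\mapsto\gamma(L_{\gamma x})$ on $\Gamma'\simeq\mathbf Z^2$ takes equal values at the two ends of all but finitely many edges of the square grid. The complement of a large square in the grid is connected, so this function is constant outside a finite set. Let $L'_x$ be that constant value.

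The family $(L'_x)$ is equivariant by construction. It agrees with $(L_x)$ at all but finitely many points of each orbit, and at every point of an orbit that has no bad point. ∎

The lattices $L'_x$, including $L'_0$, are the stalks of a $\gamma_1$-equivariant vector bundle $\mathcal V$ on $B$. Its sections have meromorphic coordinates in the basis $\mathbf e$. Consider the two annuli
$$A=\{\rho<|t|<\rho_0\},\qquad A'=\{\rho/p<|t|<\rho_0\}.$$

**Lemma 2.2.3.** *Frobenius induces an isomorphism $\varphi^*\mathcal V\simeq\mathcal V$ over $A$.*

*Proof.* The matrix $P$ defines a generically invertible meromorphic map $\varphi^*\mathcal V\to\mathcal V$ over $A$, which commutes with $\gamma_1$. The set of points where it fails to be an isomorphism is $\gamma_1$-stable and finite on each circle. It is empty by Lemma 1.1.2. ∎

### 2.3. Construction of a constant basis

The translates of $A'$ by powers of $p$ cover $\mathbf G_m$, and only consecutive ones meet. By Lemma 2.2.3, $\mathcal V|_{A'}$ extends to a vector bundle $\mathcal F$ on $\mathbf G_m$ with commuting equivariant structures for $\varphi$ and $\gamma_1$. We now use the dictionary between difference modules and bundles on Tate curves, as in [BG].

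**Lemma 2.3.1.** *We have $\mathcal F=\mathcal O\otimes_{\mathbf Q_p}D$, where $D$ is a $d$-dimensional space of global sections stable under $\varphi$ and $\gamma_1$. The eigenvalues of $\varphi$ on $D$ have $p$-adic valuations in $[0,1)$.*

*Proof.* The bundle $\mathcal F$ descends to the elliptic curve $\mathbf G_m/p^{\mathbf Z}$, where it is algebraic by rigid GAGA. It is invariant under translation by $\chi(\gamma_1)$, a point of infinite order. The same is then true of the determinant of each Harder–Narasimhan quotient. A line bundle of nonzero degree is invariant only under translations by torsion points. So our bundle is semistable of degree $0$.

By Atiyah's classification [At], after a finite Galois extension of scalars it is an iterated extension of line bundles of degree $0$. The pull-back of such a line bundle to $\mathbf G_m$ has a basis on which $\varphi$ acts by a constant $\alpha$. After multiplying this basis by a power of $t$, we have $v_p(\alpha)\in[0,1)$. Since $\mathbf G_m$ is a Stein space, $\mathcal F$ has a basis $f_1,\dots,f_d$ in which $\varphi$ is triangular, with such constants on the diagonal.

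Suppose that $f_1,\dots,f_{i-1}$ span a $\varphi$-stable space $D'$ over the field of scalars. Write
$$\varphi(f_i)=\alpha f_i+\sum_{j\in\mathbf Z}t^jx_j,\qquad x_j\in D'.$$
For $j\neq0$, the operators $\alpha-p^j\varphi$ on $D'$ are invertible, with uniformly bounded inverses. We may therefore replace $f_i$ by
$$f_i+\sum_{j\neq0}t^j(\alpha-p^j\varphi)^{-1}x_j,$$
after which $\varphi(f_i)=\alpha f_i+x_0$. By induction we obtain a space $D$ over the extended field of scalars.

The eigenvalues of $\varphi$ on $t^jD$ have valuations in $[j,j+1)$. So $D$ is the set of global sections killed by some polynomial in $\varphi$ whose roots all have valuations in $[0,1)$. This description shows that $D$ descends to $\mathbf Q_p$ and is stable under $\gamma_1$. ∎

**Lemma 2.3.2.** *The elements of $D$, viewed as sections of $\mathcal V$ over $A'$, extend meromorphically to $B$.*

*Proof.* Glue $\mathcal V$ along $A'$ to the bundle $\mathcal O\otimes D$ on $\{|t|>\rho/p\}\cup\{\infty\}$. This gives a $\gamma_1$-equivariant bundle $\mathcal W$ on $\mathbf P^1$. By GAGA, for $k$ large, $S=H^0(\mathbf P^1,\mathcal W(k\infty))$ is finite-dimensional and generates $\mathcal W(k\infty)$. Let $R$ be the characteristic polynomial of $\gamma_1$ on $S$.

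On $A'$, an element of $S$ has an expansion $\sum_{j\leq k}t^jx_j$ with $x_j\in D$. Its coefficients satisfy
$$R\bigl(\chi(\gamma_1)^j\,\gamma_1|_D\bigr)x_j=0 .$$
Since $\chi(\gamma_1)$ has infinite order, this operator is invertible for all but finitely many $j$. Hence $S\subset\mathbf Q_p[t,t^{-1}]\otimes D$.

The space $S$ contains $d$ generically independent sections, so $D\subset\mathbf Q_p(t)\cdot S$. The elements of $S$ are sections of $\mathcal V$ over all of $B$, and the lemma follows. ∎

**Theorem 2.3.3.** *There is $Y\in\mathrm{GL}_d(\mathcal M)$ such that the $\mathbf Q_p$-span of $\mathbf eY$ is stable under $\varphi$ and $\Gamma$.*

*Proof.* By Lemma 2.3.2, a basis of $D$ has the form $\mathbf eY$ with $Y$ meromorphic on $B$. Let $\Phi\in\mathrm{GL}_d(\mathbf Q_p)$ be the matrix of $\varphi$ in this basis. On $A$ we have
$$Y=P\,\varphi(Y)\,\Phi^{-1}.$$

The discs $B_i=\varphi^{-i}(B)$ increase and exhaust the unit disc. If $Y$ is meromorphic on $B_i$, the right-hand side is meromorphic on $B_{i+1}\cap C_\rho$. It agrees with $Y$ on the annulus $B_i\cap C_\rho$, so it continues $Y$ to $B_{i+1}$. Thus $Y\in\mathrm{GL}_d(\mathcal M)$, and the identity holds in $\mathcal K$.

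By Corollary 2.1.2, the matrix $J$ of any $\gamma\in\Gamma$ in the basis $\mathbf eY$ has entries in $\mathcal M$. It satisfies $\Phi\,\varphi(J)=J\Phi$. Expanding $J=\sum_jJ_jt^j$ at the origin gives $p^j\Phi J_j=J_j\Phi$. For $j\neq0$, the matrices $p^j\Phi$ and $\Phi$ have no common eigenvalue, so $J_j=0$. ∎

## 3. Representations with constant Frobenius

In this chapter, except in Lemma 3.2.2, $V$ is a $d$-dimensional representation of $G$ satisfying the following condition.

> **(P)** In some basis of $\mathcal K\otimes\mathbf D_{\mathrm{rig}}(V)$, the matrix of $\varphi$ is meromorphic on $C_\rho$ for some $\rho<\rho_0$.

By Theorem 2.3.3, we have $\mathcal K\otimes\mathbf D_{\mathrm{rig}}(V)=\mathcal K\otimes_{\mathbf Q_p}D$ for a $\mathbf Q_p$-subspace $D$ stable under $\varphi$ and $\Gamma$. We describe $V$ by a filtration on $D$, adapting the method of [Be3] for de Rham representations.

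### 3.1. The filtration

Fix $\gamma\in\Gamma$ of infinite order, a basis $\mathbf b$ of $\mathbf D_{\mathrm{rig}}(V)$ and a basis $\mathbf bZ$ of $D$. Choose $r$ with $\rho_0<r<1$ so that, on $C_r$, the matrix $Z$ is meromorphic and the matrices of $\varphi$ and $\gamma$ in the basis $\mathbf b$ are holomorphic and invertible.

**Lemma 3.1.1.** *We have $\mathcal R[1/t]\otimes D=\mathbf D_{\mathrm{rig}}(V)[1/t]$, and $\Gamma$ acts continuously on $D$.*

*Proof.* The matrices $\gamma(Z)$ and $\varphi(Z)$ are obtained from $Z$ by multiplying on both sides by invertible holomorphic matrices. So the set of poles of $Z^{\pm1}$ in $C_r$ is $\gamma$-stable. By Lemma 1.1.2, it consists of zeros of $t$.

Since $\varphi$ is étale, the order of the pole of $Z^{\pm1}$ at $\zeta_{p^{m+1}}-1$ equals its order at $\zeta_{p^m}-1$ for $m$ large. Hence $t^hZ^{\pm1}$ has entries in $\mathcal R$ for some $h$. In particular, $D$ is a finite-dimensional subspace of $t^{-h}\mathbf D_{\mathrm{rig}}(V)$, on which $\Gamma$ acts continuously. ∎

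Let $\nabla\in\mathrm{End}(D)$ be the derivative of this action: each $g\in\Gamma$ close to $1$ acts on $D$ by $\exp(\nabla\log\chi(g))$. We call an endomorphism *non-resonant* if no two of its eigenvalues differ by a nonzero integer.

We may arrange that $\nabla$ is non-resonant. Write $D=\bigoplus_RD_R$, where $R$ runs over the monic irreducible factors of the characteristic polynomial of $\nabla$. Each $D_R$ is stable under $\varphi$ and $\Gamma$. Replacing $D_R$ by $t^jD_R$ changes $R(x)$ into $R(x-j)$. We do this so that each class of polynomials modulo integral translation is represented at most once. *From now on $\nabla$ is non-resonant.*

For $m\geq0$, define a map $\iota_m$ with values in $F_m((t))\otimes D$ by
$$\iota_m(f\otimes x)=f\bigl(\zeta_{p^m}e^{t/p^m}-1\bigr)\otimes\varphi^{-m}(x),$$
whenever $f$ is meromorphic at $\zeta_{p^m}-1$. These maps commute with $\Gamma$ and satisfy
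$$\iota_{m+1}\circ\varphi=\iota_m,\qquad \iota_0\circ\varphi=\varphi\circ\iota_0 .$$
Fix $n\geq1$ with $\zeta_{p^n}-1\in C_r$. For $m\geq n$, let $\mathcal L_m$ be the $F_m[[t]]$-lattice spanned by $\iota_m(\mathbf b)$. An element $x\in\mathcal R[1/t]\otimes D$ lies in $\mathbf D_{\mathrm{rig}}(V)$ if and only if $\iota_m(x)\in\mathcal L_m$ for all large $m$.

**Proposition 3.1.2.** *There is a decreasing, exhaustive and separated filtration $(\mathrm{Fil}^j)$ of $F_n\otimes D$ by $F_n$-subspaces, stable under $\gamma$ and $1\otimes\nabla$, such that for all $m\geq n$*
$$\mathcal L_m=\sum_{j}t^{-j}F_m[[t]]\otimes_{F_n}\mathrm{Fil}^j .$$

*Proof.* The lattice $\mathcal L_{m+1}$ is also spanned by $\iota_{m+1}(\varphi\mathbf b)=\iota_m(\mathbf b)$. So it suffices to treat $m=n$.

For some $h$, the lattice $\mathcal L_n$ lies between $t^hF_n[[t]]\otimes D$ and $t^{-h}F_n[[t]]\otimes D$. It is therefore determined by an $F_n$-subspace of
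$$\bigoplus_{-h\leq j<h}t^jF_n\otimes D .$$
This subspace is stable under $\gamma$. Take the logarithm of a nontrivial power of $\gamma$ that lies in $\Gamma_n$ and is close to $1$. We find that the subspace is stable under the operator acting on the $j$-th summand by $j+\nabla$.

By non-resonance, the operators $j+\nabla$ have pairwise disjoint spectra. The subspace is thus the sum of its intersections with the summands, and we write these as $t^j\mathrm{Fil}^{-j}$. They are stable under $\gamma$ and $\nabla$. The filtration is decreasing because $t\mathcal L_n\subset\mathcal L_n$. ∎

### 3.2. The endomorphism $\Theta$

We now remove the action of $\Gamma$ on $D$ by a twist. A similar untwisting is used for Lubin–Tate $(\varphi,\Gamma)$-modules in [Be4].

**Proposition 3.2.1.** *There is a non-resonant $\Theta\in\mathrm{End}_G(V)$ such that $V(-\Theta)$ is a crystalline representation of $G_{F_m}$ for $m$ large.*

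*Proof.* The $\mathcal R[1/t]$-linear endomorphism $1\otimes\nabla$ of $\mathcal R[1/t]\otimes D$ commutes with $\varphi$, with $\Gamma$ and with the maps $\iota_m$. By Proposition 3.1.2 it preserves each $\mathcal L_m$, hence it preserves $\mathbf D_{\mathrm{rig}}(V)$. By Theorem 1.3.1(1), it comes from some $\Theta\in\mathrm{End}_G(V)$, which has the same minimal polynomial as $\nabla$.

For $m$ large, $\mathbf D_{\mathrm{rig}}(V(-\Theta))$ is the module $\mathbf D_{\mathrm{rig}}(V)$ with $g\in\Gamma_m$ acting by
$$\exp\bigl(-(1\otimes\nabla)\log\chi(g)\bigr)\circ g .$$
This action is trivial on $D$. By Theorem 1.3.1(2), $\mathbf D_{\mathrm{cris}}(V(-\Theta))$ contains $D$, so it has dimension $d$. ∎

**Lemma 3.2.2.** *Let $V$ be a representation of $G_K$, and let $\Theta\in\mathrm{End}_{G_K}(V)$ be non-resonant, with $V(-\Theta)$ crystalline over some $K_m$.*

1. *The operator $1\otimes\Theta$ is a polynomial in $\mathrm{Sen}(V)$. In particular, $\Theta$ commutes with $\mathrm{End}_{G_K}(V)$ and preserves every subspace of $V$ that is stable under an open subgroup.*
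2. *If $V$ is Hodge–Tate, or is irreducible with an integral Sen weight, then $\Theta$ is an integer and $V$ becomes crystalline over some $K_m$.*

*Proof.* The operator $\mathrm{Sen}(V(-\Theta))$ is diagonalisable with integral eigenvalues, and it commutes with $\Theta$. On its $j$-eigenspace we have $\mathrm{Sen}(V)=j+\Theta$.

Let $\mu$ be the minimal polynomial of $\Theta$. The polynomials $\mu(x-j)$ are pairwise coprime. So there is a polynomial $R$ with $R(x)\equiv x-j \pmod{\mu(x-j)}$ for each $j$ that occurs. Then $R(\mathrm{Sen}(V))=1\otimes\Theta$, which gives (1).

If $V$ is Hodge–Tate, then $\Theta$ is diagonalisable with integral eigenvalues, and these are all equal by non-resonance. If $V$ has an integral Sen weight, then $\Theta$ has an integral eigenvalue $i$. When $V$ is irreducible, this forces $\ker(\Theta-i)=V$. In both cases $V$ is, over some $K_m$, a Tate twist of $V(-\Theta)$. ∎

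### 3.3. Computation of $\mathbf D^+(V)$

For $1\leq m\leq n$, put $\mathrm{Fil}^j_m=\mathrm{Fil}^j\cap(F_m\otimes D)$. Let $\mathrm{Fil}^j_0$ be the largest $\varphi$-stable subspace of $D$ contained in $\mathrm{Fil}^j$. We extend the definition of $\mathcal L_m$ to $0\leq m\leq n$ by
$$\mathcal L_m=\sum_jt^{-j}F_m[[t]]\otimes_{F_m}\mathrm{Fil}^j_m .$$
Finally, put
$$M=\{x\in\mathcal R^+[1/t]\otimes D \;:\; \iota_m(x)\in\mathcal L_m\text{ for all }m\geq0\}.$$

**Theorem 3.3.1.** *The representation $V$ has finite height, and $\mathcal R^+\otimes_{\mathcal E^+}\mathbf D^+(V)=M$. Up to a unit of $\mathcal E^+$, the determinant of $\varphi$ in a basis of $\mathbf D^+(V)$ is*
$$\prod_{m=1}^n\left(\frac{\varphi^m(X)}{\varphi^{m-1}(X)}\right)^{h_m},\qquad h_m=\sum_j\bigl(\dim_{F_m}\mathrm{Fil}^j_m-\dim_{F_{m-1}}\mathrm{Fil}^j_{m-1}\bigr).$$

*Proof.* The module $M$ consists of the sections of the vector bundle obtained from $\mathcal O\otimes D$ by prescribing the completed stalk $\mathcal L_m$ at each point $\zeta_{p^m}-1$. So $M$ is free of rank $d$ over $\mathcal R^+$, and $\mathcal R\otimes M=\mathbf D_{\mathrm{rig}}(V)$. It is stable under $\gamma$. It is stable under $\varphi$ because $\mathcal L_{m-1}\subset\mathcal L_m$ and $\varphi(\mathcal L_0)=\mathcal L_0$.

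We descend $M$ to $\mathcal E^+$ by Kisin's argument [Ki, Lemma 1.3.13]. By Proposition 1.1.1, $M$ and $\mathbf D^\dagger(V)$ have a common basis $\mathbf n$. Its $\mathcal E^+$-span is $\mathbf N=M\cap\mathbf D^\dagger(V)$, which is stable under $\varphi$ and $\gamma$.

Let $T$ be a stable lattice in $V$. Since $\mathcal E^+\cap\mathcal O_{\mathcal E}=\mathbf Z_p[[X]]$, the module $\mathbf N\cap\mathbf D(T)$ is finitely generated over $\mathbf Z_p[[X]]$. It is $\varphi$-stable and spans $\mathbf N$ over $\mathbf Q_p$. By Proposition 1.2.1(2) we have $\mathbf N\subset\mathbf D^+(V)$, so $V$ has finite height.

We next prove the reverse inclusion. By Proposition 1.2.1(1), $\mathbf D^+(V)/\mathbf N$ is a finitely generated torsion $\mathcal E^+$-module. Its support is finite and $\gamma$-stable, so it consists of zeros of $t$. Hence $\mathbf D^+(V)\subset\mathcal R^+[1/t]\otimes D$, and $\iota_k(\mathbf D^+(V))\subset\mathcal L_k$ for $k$ large.

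Let $x\in\mathbf D^+(V)$ and $m\geq0$. For $k$ large,
$$\iota_m(x)=\iota_k(\varphi^{k-m}x)\in\mathcal L_k\cap\bigl(F_m((t))\otimes D\bigr).$$
For $m\geq1$, this intersection is $\mathcal L_m$. For $m=0$, apply the same argument to each $\varphi^i(x)$. It shows that the coefficient of $t^{-j}$ in $\iota_0(x)$ lies in $\mathrm{Fil}^j$, together with all its images under powers of $\varphi$. This coefficient therefore lies in $\mathrm{Fil}^j_0$. Thus $x\in M\cap\mathbf D^\dagger(V)=\mathbf N$.

Finally, the determinant of $\varphi$ in the basis $\mathbf n$ can vanish only at zeros of $t$. It does not vanish at $0$, since $\varphi(\mathcal L_0)=\mathcal L_0$. For $m\geq1$ we have $\iota_m(\varphi\mathbf n)=\iota_{m-1}(\mathbf n)$. So its order at $\zeta_{p^m}-1$ is the length of $\mathcal L_m/(F_m\otimes_{F_{m-1}}\mathcal L_{m-1})$. This length is $h_m$ for $m\leq n$ and $0$ for $m>n$. An element of $\mathcal E^+$ is determined up to a unit by its divisor, which gives the formula. ∎

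## 4. The classification

We first assemble the results over $\mathbf Q_p$, and then reduce the general case to them.

### 4.1. The case $K=\mathbf Q_p$

**Theorem 4.1.1.** *The following conditions on a representation $V$ of $G$ are equivalent:*

1. *$V$ has finite height;*
2. *$V$ satisfies* (P);
3. *there is a non-resonant $\Theta\in\mathrm{End}_G(V)$ such that $V(-\Theta)$ is crystalline over some $F_n$;*
4. *$V|_H$ is the restriction of a crystalline representation of some $G_{F_n}$.*

*Proof.* Assume (1). By Proposition 1.2.1(1), a basis of $\mathbf D^+(V)$ is a basis of $\mathbf D^\dagger(V)$, and the matrix of $\varphi$ in it has entries in $\mathcal E^+$. This gives (2). The converse is Theorem 3.3.1.

Proposition 3.2.1 gives (2)⇒(3), and (3)⇒(4) is clear. Under (4), Theorem 1.3.1(2) gives a basis of $\mathbf D_{\mathrm{rig}}(V)[1/t]$ in which $\varphi$ is constant, so (2) holds. ∎

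Together with Lemma 1.2.2, Theorem 3.3.1 now computes $\mathbf D^+(V)$ for every representation of $G$. The following example completes the proof of Theorem B.

**Example 4.1.2.** Let $V$ be the dual of the rational Tate module of a Tate curve over $\mathbf Q_p$. Then $\mathbf D_{\mathrm{st}}(V)$ has a basis $e_0,e_1$ with
$$\varphi e_0=e_0,\qquad \varphi e_1=pe_1,\qquad Ne_1=e_0 .$$
By Theorem 1.3.1(3), $\mathbf D_{\mathrm{rig}}(V)[1/t]$ has the basis $e_0$, $e_1+c\log(X)e_0$, for some constant $c\neq0$. In this basis the matrix of $\varphi$ is
$$\begin{pmatrix}1&c\log\bigl(\varphi(X)/X^p\bigr)\\0&p\end{pmatrix}.$$
It is holomorphic on $C_{\rho_0}$, because $\varphi(X)/X^p=\prod_{\zeta\in\mu_p}\bigl(1-(\zeta-1)/X\bigr)$.

However, $V$ is Hodge–Tate and not potentially crystalline. By Theorem 4.1.1 and Lemma 3.2.2, it does not have finite height.

### 4.2. Descent to the maximal abelian subfield

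**Lemma 4.2.1.** *Every representation $V$ of $G_K$ of finite height is a quotient of $U|_{G_K}$ for some representation $U$ of $G$ of finite height.*

*Proof.* Let $I=\mathbf Q_p[G]\otimes_{\mathbf Q_p[G_K]}V$, and let $\mathrm{pr}:I\to V$ be the $G_K$-equivariant projection onto $1\otimes V$. For $x\in\mathbf D^+(V)$, the element
$$\sum_{h\in H/H_K}h(1\otimes x)$$
lies in $(\mathbf B^+\otimes I)^H$. It projects to $x$, because $H\cap G_K=H_K$.

Let $U\subset I$ be the subrepresentation given by Lemma 1.2.2. Then $\mathbf B\otimes\mathrm{pr}(U)$ contains $\mathbf D^+(V)$, which spans $\mathbf B\otimes V$. So $\mathrm{pr}(U)=V$. ∎

**Lemma 4.2.2.** *If $U$ is a representation of $G$ of finite height, then the images of $G_K$ and $G_{K^a}$ in $\mathrm{GL}(U)$ have the same Zariski closure.*

*Proof.* By condition (4) of Theorem 4.1.1, the representations of $G$ of finite height are stable under direct sums, tensor products and duals. They are stable under quotients, hence by duality under subquotients. Let $\mathbf G$ be the Zariski closure of the image of $G$ in $\mathrm{GL}(U)$. It follows that every algebraic representation of $\mathbf G$ has finite height.

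Apply this to the regular representation of $\pi_0(\mathbf G)$. It has finite image, so it is Hodge–Tate. By Theorem 4.1.1 and Lemma 3.2.2, it is crystalline over some $F_n$. A crystalline representation with finite image is unramified. Therefore $G\to\pi_0(\mathbf G)$ factors through $\mathrm{Gal}(\mathbf Q_p^{\mathrm{ab}}/\mathbf Q_p)$.

The closure of the image of an open subgroup of $G$ contains the identity component of $\mathbf G$, so it is determined by its image in $\pi_0(\mathbf G)$. The groups $G_K$ and $G_{K^a}$ have the same image in $\mathrm{Gal}(\mathbf Q_p^{\mathrm{ab}}/\mathbf Q_p)$, which proves the lemma. ∎

**Proposition 4.2.3.** *Restriction from $G_{K^a}$ to $G_K$ is an equivalence between the categories of representations of finite height.*

*Proof.* Let $V$ be a representation of $G_K$ of finite height, and write $V=U/U_1$ as in Lemma 4.2.1. By Lemma 4.2.2, the $G_K$-stable subspace $U_1$ is stable under $G_{K^a}$. So $V$ extends to a representation of $G_{K^a}$. This extension has finite height, being a quotient of $U|_{G_{K^a}}$.

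Now let $V_1'$ and $V_2'$ be representations of $G_{K^a}$ of finite height. By Lemma 4.2.1, they are quotients of one representation $U$ of $G$ of finite height. The common Zariski closure of $G_K$ and $G_{K^a}$ in $\mathrm{GL}(U)$ acts algebraically on $\mathrm{Hom}(V_1',V_2')$. So the two groups have the same invariants in this space. ∎

### 4.3. Main results

*Proof of Theorem A.* Assume (1), and let $V'=U/U_1$ be the extension to $G_{K^a}$ constructed in Proposition 4.2.3. By Theorem 4.1.1, there is a non-resonant $\Theta\in\mathrm{End}_G(U)$ with $U(-\Theta)$ crystalline over some $F_n$. By Lemma 3.2.2(1), $\Theta$ preserves $U_1$. It thus induces a non-resonant endomorphism of $V'$. Over $K^a_n$, the representation $V'(-\Theta)$ is a quotient of $U(-\Theta)$, so it is crystalline. This proves (2).

For (2)⇒(3), take $L=K^a_n$ and $W=V'(-\Theta)$.

Assume (3), and let $U$ be the representation of $G$ induced from $W$. Its restriction to $G_L$ is a sum of conjugates of $W$, so it is crystalline. The field $L$ lies in an unramified extension of some $F_n$, and being crystalline depends only on the action of inertia. So $U$ is crystalline over $F_n$, and it has finite height by Theorem 4.1.1. The quotient $W$ of $U|_{G_L}$ then has finite height. Since $H_K\subset H_L$, so does $V$. ∎

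*Proof of Corollary C.* (1) The endomorphism $\Theta$ found above is non-resonant, so Lemma 3.2.2(2) applies.

(2) Note that $K_0\subset K^a$. Suppose that the filtration is defined over $K^a$. We obtain a filtered $\varphi$-module over $K^a$ with the same subobjects and the same Hodge and Newton numbers, so it is weakly admissible. By the theorem of Colmez and Fontaine [CF], it comes from a crystalline representation of $G_{K^a}$. This representation restricts to $V$, which therefore has finite height by Theorem A.

Conversely, suppose that $V$ is crystalline and of finite height. Let $V'$ be its extension of finite height to $G_{K^a}$. Then $V'$ is Hodge–Tate, so by (1) it is crystalline over some $K^a_n$. Thus the inertia group of $K^a$ acts on $\mathbf D_{\mathrm{pst}}(V')$ through its image in $\mathrm{Gal}(\mathbf Q_p^{\mathrm{ab}}/\mathbf Q_p)$.

The groups $G_K$ and $G_{K^a}$ have the same image there. Since $\mathbf Q_p^{\mathrm{ab}}$ contains the maximal unramified extension of $\mathbf Q_p$, their inertia subgroups also have the same image. The inertia group of $K$ acts trivially, so $V'$ is crystalline. The filtration of $V$ is then obtained from that of $V'$ by extension of scalars.

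(3) If $K=K^a$, then every crystalline representation has finite height by (2). Conversely, suppose that the rational Tate module $V$ of a Lubin–Tate group of $K$ has finite height. By Proposition 4.2.3, it extends to a representation $V'$ of $G_{K^a}$, and the action of the field $K$ commutes with $G_{K^a}$. The space $\mathbf D_{\mathrm{dR}}(V')/\mathrm{Fil}^0$ is a line over $K^a$, because the formal group has dimension $1$. The action of $K$ on this line gives a $\mathbf Q_p$-embedding $K\to K^a$. Hence $K=K^a$.

(4) Suppose that $V$ has finite height. By Lemma 3.2.2(1), $\Theta$ is $E$-linear, so $\Theta\in E$ by absolute irreducibility. After enlarging $E$, the character $\exp(\Theta\log\chi)$ of $\Gamma_n$ extends to a character $\delta$ of $\Gamma$. Then $V(\delta^{-1})$ is crystalline over $F_n$.

Conversely, a twist by a character of $\Gamma$ does not change the restriction to $H$. Enlarging $E$ replaces the underlying $\mathbf Q_p$-representation by a sum of copies of it. So Theorem 4.1.1 shows that $V$ has finite height. ∎
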